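\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bR{\mathbb R}
\def\mL{\mathcal L}
\def\mA{\mathcal A}
\def\mC{\mathcal C}
\def\mD{\mathcal D}
\def\mE{\mathcal E}
\def\del{\partial}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Toric K\"ahler--Einstein metrics and non-simple convex polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the boundary behaviour of the toric K\"ahler--Einstein metric, and of the
K\"ahler--Ricci solitons, of an arbitrary compact convex polytope, which need be neither
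simple nor rational. The metric is uniformly equivalent to the Guillemin metric. At every
boundary point it converges at a polynomial rate to the product of a flat factor and a
toric Calabi--Yau cone. The convergence holds for the metric tensor on a whole
neighbourhood, even when the link of the cone is singular. We deduce an explicit formula
for the symplectic potential up to a Lipschitz function. It reduces to the Guillemin
potential exactly when the polytope is simple.
\end{abstract}

\maketitle

\section{Introduction}

K\"ahler--Einstein metrics are known to exist on large classes of singular varieties, but
their shape near the singular set is understood in few cases. Hein and Sun~\cite{HS} proved
polynomial convergence to a Ricci-flat cone at certain isolated singularities, and
Zhang~\cite{Zh} treated further singularities whose tangent cone has a smooth link. For
singular links, Chiu and Sz\'ekelyhidi~\cite{CS} obtained a polynomial rate for K\"ahler
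potentials, on non-collapsed limits of smooth polarized K\"ahler--Einstein manifolds that
are locally biholomorphic to their tangent cone. This controls the metric tensor away from
the singular set of the cone. In this paper we treat the toric Fano case with no assumption
on the singularities. We first recall its description by polytopes.

Let $P\subset\bR^n$ be a bounded open convex polytope containing the origin, with $d$ facets,
$$P=\{L_1>0,\dots,L_d>0\},\qquad L_k(x)=1+\nu_k\cdot x .$$
In the language of~\cite{Leg}, $(P,\nu)$ is a monotone labelled polytope with preferred
point $0$. Let $W$ be a smooth concave function on a neighbourhood of $\overline P$ with
$\int_P x\,e^{W}dx=0$. We study the smooth convex solutions of
\begin{equation}\label{KE}
\log\det D^2u=x\cdot\nabla u-u+W,\qquad \nabla u:P\to\bR^n\ \text{ a diffeomorphism}.
\end{equation}
When $W=0$, so that the origin is the barycenter of $P$, the function $u/2$ is the
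symplectic potential of a K\"ahler--Einstein metric on $P\times\bR^n$. When $W$ is linear,
it is that of a K\"ahler--Ricci soliton.

Suppose that $P$ is \emph{simple}, that is, exactly $n$ facets meet at each vertex, and that
$W$ is linear. Extending the theorem of Wang and Zhu~\cite{WZ}, Legendre~\cite{Leg} showed
that \eqref{KE} has a solution which differs from the \emph{Guillemin potential}~\cite{Gu}
$$u_G=\sum_{k=1}^d L_k\log L_k$$
by a function smooth on $\overline P$. For general $P$, Berman and
Berndtsson~\cite[Theorem 1.1]{BB} proved that \eqref{KE} has a solution, unique up to a
linear function and H\"older continuous on $\overline P$ with any exponent less than $1$.
They also pointed out that the local models at singular points were not known. The
regularity results of~\cite{Ru,HuS} for the Guillemin boundary problem concern simple
polytopes.

From now on $P$ is arbitrary and $u$ is the solution of \eqref{KE}. Our first result compares
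$u$ with $u_G$, which still defines a natural metric in this generality~\cite{BGL}.

\begin{theorem}\label{theo1}
There is a constant $C$ such that, as quadratic forms on $P$,
$$\frac{dL_k^2}{L_k}\le D^2u\le C\sum_{j=1}^d\frac{dL_j^2}{L_j}\qquad(k=1,\dots,d).$$
In particular $\frac1d D^2u_G\le D^2u\le C\,D^2u_G$.
\end{theorem}

Let $F$ be a face of $P$; faces are always proper and non-empty. Let $I_F$ index the facets
containing $F$, and let $E_F$ be the linear space parallel to $F$. The forms $\nu_k$,
$k\in I_F$, cut out a pointed cone in $\bR^n/E_F$. By work of Futaki--Ono--Wang~\cite{FOW}
and, in general, Berman~\cite{Be}, this cone carries the potential $v_F$ of a Calabi--Yau
cone metric. Its Reeb vector $\xi_F$ is the volume minimizer of
Martelli--Sparks--Yau~\cite{MSY}; see \S\ref{subCone}. A spectral gap $\alpha_F>0$ of this
cone is defined in \S\ref{subLinear}. Our main result is the following.

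\begin{theorem}\label{theo2}
Let $p$ lie in the relative interior of a face $F$. Choose a complement of $E_F$ containing
$p$, identify it with $\bR^n/E_F$, and write $x=p+z+y$ with $z\in E_F$ and $y$ in the
complement. Put $\varrho=|z|^2+|y|$. There is a positive definite quadratic form $Q_p$ on
$E_F$ and a function
$$M_p=\tfrac12Q_p(z)+v_F(y)+(\text{affine function})$$
such that, at all points of $P$ near $p$,
$$|u-M_p|\le C\varrho^{1+\alpha},\qquad
(1-C\varrho^\alpha)D^2M_p\le D^2u\le(1+C\varrho^\alpha)D^2M_p .$$
Here $\alpha>0$ is any number less than $\min(\alpha_F,\frac12)$, or less than
$\min(\alpha_F,1)$ if $F$ is a vertex, and $C$ does not depend on $x$.
\end{theorem}

\begin{rem}
The example of the square shows that the bounds $\frac12$ and $1$ cannot be raised. The
number $\alpha_F$ is the threshold given by the linearized equation. We do not prove that it
is sharp for the solutions of \eqref{KE}.
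\end{rem}

These local models fit together into a global formula. Regard $\xi_F$ as an affine function
on $\bR^n$ vanishing on $F$. Define affine functions $\lambda_F$, by induction on the
codimension, and then a function $u_P$, by
\begin{equation}\label{uP}
\sum_{F'\supseteq F}\lambda_{F'}=\xi_F,\qquad L_F=\sum_{k\in I_F}L_k,\qquad
u_P=\sum_F\lambda_F\log L_F .
\end{equation}

\begin{theorem}\label{theo3}
The function $u-u_P$ is Lipschitz on $P$. The function $u-u_G$ is Lipschitz if and only if
$P$ is simple, in which case $u_P=u_G$.
\end{theorem}

Thus simplicity is necessary for the boundary condition in the theorem of~\cite{Leg}, and
$u_P$ takes the place of $u_G$ in general. In \S\ref{subSing} we interpret these results for
singular K\"ahler--Einstein metrics on toric Fano varieties.

Theorem~\ref{theo1} is proved by the maximum principle. The main point is that $1/u_{ee}$ is
a supersolution of a Hamilton--Jacobi equation, so that no bound on $u_{ee}$ is needed in
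advance. Theorem~\ref{theo2} rests on a Liouville theorem on polyhedral cones and on blow-up
arguments in the manner of~\cite{Si,Se}. The use of a non-concentration estimate near the
singular set follows an idea of~\cite{CS}. An induction on the codimension of the faces then
carries the estimates from the potential to the metric.

\section{Monotone polytopes and Calabi--Yau cones}

We write $A:D^2=\sum A_{ij}\del_i\del_j$ and denote directional derivatives by subscripts.
The letters $c$ and $C$ denote positive constants which may change from line to line.

\subsection{The linearized operator}
Put $t=\nabla u$ and let $\phi=x\cdot\nabla u-u$. As a function of $t$, $\phi$ is the
Legendre transform of $u$, so $H:=(D^2u)^{-1}=D_t^2\phi$, and $\phi\to+\infty$ at $\del P$.
Equation \eqref{KE} reads $\log\det D^2_t\phi+W(\nabla_t\phi)=-\phi$. By a theorem of
Klartag~\cite[Theorem 1.1]{K}, which uses the concavity of $W$,
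\begin{equation}\label{klartag}
\operatorname{tr}H\le2\sup\nolimits_P|x|^2 .
\end{equation}
The linearized operator, in the two systems of coordinates, is
$$\mL=H:D_x^2-x\cdot\nabla_x=(D^2_t\phi)^{-1}:D_t^2+\nabla W(x)\cdot\nabla_t .$$
It satisfies $\mL L_k=1-L_k$ and $\mL\phi=n+x\cdot\nabla W$. Let $e$ be a vector and $\nu$ a
covector, and put $w=u_{ee}$ and $h=H(\nu,\nu)=\phi_{\nu\nu}$. Differentiating the two forms
of the equation twice gives
\begin{equation}\label{bochner}
\mL w=|D^2u_e|^2+w+W_{ee},\qquad
\mL h=|D_t^2\phi_\nu|^2-h-D^2W(H\nu,H\nu),
\end{equation}
with norms taken in the metric $D^2u=D^2_t\phi$. Note also that, for an affine function
$L>0$, the inequality $D^2u\ge dL^2/L$ is equivalent to $H(dL,dL)\le L$.

\subsection{The cone attached to a face}\label{subCone}
Let $V$ be a vector space of dimension $m\ge1$. Let $\ell_k$, $k\in I$, be linear forms
spanning $V^*$, and let $\gamma\in V$ satisfy $\ell_k(\gamma)=1$ for all $k$. Put
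$\mC_0=\{y\in V: \ell_k(y)>0\text{ for all }k\}$. The strictly convex function
\begin{equation}\label{vol}
\xi\longmapsto\log\int_{\mC_0}e^{-\xi\cdot y}dy+\xi\cdot\gamma
\end{equation}
has a unique critical point $\xi$ in the interior of the dual cone. It satisfies
$\xi\cdot\gamma=m$, and it minimizes the volume of~\cite{MSY} under this constraint.

By~\cite[Theorem 2.2]{Be} there is a smooth positive convex function $\phi_0$ on $V^*$,
unique up to translation, such that
\begin{equation}\label{berman}
\det D^2\phi_0=\mathrm{const}\cdot e^{\gamma\cdot t},\qquad
\phi_0(t+\tau\xi)=e^\tau\phi_0(t),\qquad
\overline{\nabla\phi_0(V^*)}=\overline{\mC_0}.
\end{equation}
(The case $m=1$ is elementary.) Its Legendre transform $v_0$ is defined on $\mC_0$ up to a
linear function, and
\begin{equation}\label{homog}
v_0(ry)=rv_0(y)+r\log r\;\xi\cdot y,\qquad D^2v_0(y)\,y=\xi .
\end{equation}

For a face $F$ we take $V=\bR^n/E_F$, $I=I_F$ and $\ell_k=\nu_k$, and we let $\gamma$ be the
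class of $-p$ for any $p\in F$. This defines $v_F=v_0$ and $\xi_F=\xi$. As an affine
function, $\xi_F(x)=\xi\cdot(x-p)$.

\subsection{The Brascamp--Lieb inequality}
We need the inequality of~\cite{BL} with its case of equality, and recall the usual proof.

\begin{lemma}\label{lemBL}
Let $\mu=e^{-U}dt$ be a probability measure on $\bR^m$, with $U$ smooth and $D^2U>0$. For
smooth $w\in L^2(\mu)$,
$$\Var_\mu w\le\int(D^2U)^{-1}(\nabla w,\nabla w)\,d\mu .$$
Equality implies that $Y=(D^2U)^{-1}\nabla w$ is constant.
\end{lemma}

\begin{proof}
We may assume that $\int w\,d\mu=0$ and that the right-hand side, say $J$, is finite. For
$g\in C_c^\infty$, integration by parts gives
$$\|w+\Delta g-\nabla U\cdot\nabla g\|^2_{L^2(\mu)}
=\Var_\mu w-J+\int\big(|D^2g|^2+D^2U(\nabla g-Y,\nabla g-Y)\big)d\mu .$$
The functions $\Delta g-\nabla U\cdot\nabla g$ are dense among the functions of mean zero in
$L^2(\mu)$, see~\cite{CFM}. So the left-hand side tends to $0$ along a sequence $g_j$, which
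gives the inequality. In case of equality, $\nabla g_j\to Y$ and $D^2g_j\to0$ in
$L^2_{loc}$.
\end{proof}

\section{Proof of Theorem~\ref{theo1}}

\subsection{The lower bound}
Let $L=L_k$ and $h=H(\nu_k,\nu_k)$. By the Cauchy--Schwarz inequality,
$|dh|^2\le h\,|D^2_t\phi_{\nu_k}|^2$. Since $W$ is concave, \eqref{bochner} gives
$\mL\log h\ge-1$. For $\delta,\eps\in(0,1)$ the function
$$\log h-\log(L+\delta)-\eps\phi$$
tends to $-\infty$ at $\del P$, by \eqref{klartag}. At a point where it is maximal,
$$0\ge-1-\frac{1-L}{L+\delta}+\frac h{(L+\delta)^2}-C\eps
=\frac1{L+\delta}\Big(\frac h{L+\delta}-1-\delta\Big)-C\eps .$$
Hence $h/(L+\delta)\le(1+\delta+C\eps)e^{\eps(\phi-\min\phi)}$ on all of $P$. Letting
$\eps,\delta\to0$, we get
\begin{equation}\label{hL}
H(dL_k,dL_k)\le L_k ,
\end{equation}
which is the lower bound in Theorem~\ref{theo1}.

\subsection{A barrier}
Fix a smooth function $b\ge0$ on $[0,\infty)$ with compact support, such that
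$b(\sigma)=1+\sigma$ on $[0,4]$ and $b'\ge-1/(2d)$ everywhere. Put
$$\Phi(\sigma)=\int_\sigma^\infty b(\tau)\,\frac{d\tau}\tau .$$
Then $\Phi$ is non-negative and non-increasing, and $\Phi(\sigma)\to\infty$ as $\sigma\to0$.

\begin{lemma}\label{lemBarrier}
Let $\mA$ be the sum of $A:D^2$, with $A\ge0$, and a vector field. Let $\kappa\in\{0,1\}$.
Suppose that at most $d$ positive affine functions $L_k$ are given, with
$A(dL_k,dL_k)\le L_k$ and $\mA L_k=1-\kappa L_k$. Then $\mA\log L_k\ge-\kappa$. Moreover,
for $s>0$ and $\epsilon_k\in\{0,1\}$, the function $\Psi=\sum_k\Phi(\epsilon_k+L_k/s)$
satisfies
$$\mA\Psi\le-\frac1{2s}+\kappa\,d\max b\qquad\text{wherever }\min_kL_k\le3s .$$
\end{lemma}

\begin{proof}
The first claim follows from $\mA\log L_k=L_k^{-1}-\kappa-A(dL_k,dL_k)L_k^{-2}$. Put
$\sigma=\epsilon_k+L_k/s$ and write $A(dL_k,dL_k)=\vartheta s\sigma$ with
$\vartheta\in[0,1]$. Then
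$$\mA\Phi(\sigma)\le\frac{\Phi'+\vartheta\sigma\Phi''}s+\kappa b
=-\frac1s\Big((1-\vartheta)\frac b\sigma+\vartheta b'\Big)+\kappa b .$$
The bracket is always at least $-1/(2d)$, and it is at least $1$ if $\sigma\le4$. Summing
over $k$ gives the result.
\end{proof}

\subsection{The upper bound}
Fix a vector $e\ne0$, and put $w=u_{ee}$ and $\rho=1/w$. We repeat a computation familiar
from Pogorelov's estimate. Let $B=D^2u_e$, written in a $D^2u$--orthonormal basis whose
first vector is $e/\sqrt w$. Then
$$|dw|^2=w\sum_jB_{1j}^2,\qquad B_{11}=\frac{w_e}w,\qquad
|B|^2\ge2\sum_jB_{1j}^2-B_{11}^2 .$$
Since $\mL\rho=-\mL w/w^2+2|dw|^2/w^3$, formula \eqref{bochner} yields
\begin{equation}\label{HJ}
\mL\rho\le(\del_e\rho)^2+C\rho^2 .
\end{equation}

\begin{lemma}\label{lemDir}
Let $K=\{k:\nu_k\cdot e\ne0\}$. Then $u_{ee}\le C_e/\min_{k\in K}L_k$ on $P$.
\end{lemma}

\begin{proof}
Let $J(s)$ be the infimum of $\rho$ on $\{\min_{k\in K}L_k\ge s\}$, and let $J_*(s)$ be its
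infimum on the compact set $\{\min_kL_k\ge s\}$. Then $J_*\ge J$ and $J_*>0$, the infimum
over the empty set being $+\infty$.

Let $s\le s_0:=1/(4d\max b)$. Take $\Psi$ as in Lemma~\ref{lemBarrier}, with $\epsilon_k=0$
for $k\in K$ and $\epsilon_k=1$ otherwise. Put $f=1-c_0\Psi$ with $c_0=1/(2d\Phi(1))$. Then:
\begin{itemize}
\item[-] $f\le1$, and $f\ge\frac12$ where $\min_KL_k\ge s$;
\item[-] $f\to-\infty$ as $\min_KL_k\to0$;
\item[-] where $f>0$ we have $\min_KL_k\ge cs$, and therefore $|\del_ef|\le C/s$;
\item[-] $\mL f\ge c_0/(4s)$ where $\min_kL_k\le3s$, by \eqref{hL} and
Lemma~\ref{lemBarrier}.
\end{itemize}
Let $a=\min(J_*(3s),c_1s)$, where $c_1$ is a small constant independent of $s$. We claim
that $af\le\rho$. If not, then for small $\eps>0$ the function
$$af-\rho+\eps\sum_{k\notin K}\log\frac{L_k}{\sup_PL_k}$$
is positive somewhere. It tends to $-\infty$ at $\del P$, so it has a positive maximum in
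$P$. At the maximum point $\rho<af\le a\le J_*(3s)$, hence $\min_kL_k<3s$. The last sum is
constant in the direction $e$, so $\del_e\rho=a\,\del_ef$ at that point. By \eqref{HJ},
$$0\ge a\mL f-\mL\rho-\eps d\ge\frac{c_0a}{4s}-\frac{Ca^2}{s^2}-\eps d .$$
This is impossible if $c_1$, and then $\eps$, are small enough. The claim follows, and gives
$$J(s)\ge\tfrac12\min\big(J_*(3s),c_1s\big).$$
In particular $J(s_0)>0$, and
$$\frac{J(s)}s\ge\min\Big(\frac32\cdot\frac{J(3s)}{3s},\ \frac{c_1}2\Big)\qquad(s\le s_0).$$
So $J(s)\ge cs$ for $s=3^{-j}s_0$, $j\ge0$. As $J$ is non-decreasing and the $L_k$ are
bounded, the lemma follows.
\end{proof}

Now fix $x\in P$. List the normals in order of increasing $L_k(x)$, and keep those which are
not in the span of the earlier ones. This gives a basis $\nu_{k_1},\dots,\nu_{k_n}$, with
dual basis $e_1,\dots,e_n$. If $\nu_k\cdot e_i\neq0$, then $\nu_k$ does not precede
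$\nu_{k_i}$ in the list, so $L_k(x)\ge L_{k_i}(x)$. Only finitely many vectors $e_i$ occur as
$x$ varies. By Lemma~\ref{lemDir}, at $x$,
$$D^2u\le n\sum_iu_{e_ie_i}\,dL_{k_i}^2\le C\sum_i\frac{dL_{k_i}^2}{L_{k_i}} .$$
This proves Theorem~\ref{theo1}.

\section{Geometry on polyhedral cones}\label{secCones}

\subsection{Norms and rescaling}
Let $V,\ell_k,\gamma,\mC_0,\xi,v_0$ be as in \S\ref{subCone}, with $|I|\le d$. Let $E$ be a
Euclidean space, possibly zero. On $\mC=E\times\mC_0$, with coordinates $x=(z,y)$, put
$$G=|dz|^2+\sum_{k\in I}\frac{d\ell_k^2}{\ell_k},\qquad N=|z|^2+\sum_{k\in I}\ell_k(y),
\qquad B_R=\{x\in\mC:N<R\}.$$
Set $\omega=\frac12$ if $E\ne0$, and $\omega=1$ if $E=0$. For a strictly convex function $v$
we write
$$f_v=\log\det D^2v+\del_\gamma v .$$

\begin{definition}
Fix $\Lambda\ge1$. A function $v\in C^\infty(B_R)$ is \emph{admissible} if
\begin{equation}\label{adm}
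\Lambda^{-1}G\le D^2v\le\Lambda G,\qquad D^2v\ge d\ell_k^2/\ell_k\quad(k\in I),
\end{equation}
and $|df_v|_G\le\Lambda N^{\omega-1/2}$. It is an \emph{entire solution} if moreover
$R=\infty$ and $f_v$ is constant.
\end{definition}

Constants may now depend on the cone and on $\Lambda$. Admissibility is preserved by adding
affine functions, and by translations along $E$ (on a smaller domain). Put
$$\delta_r(z,y)=(\sqrt r\,z,ry),\qquad v^{(r)}=r^{-1}v\circ\delta_r .$$
Rescaling preserves \eqref{adm}, and $f_{v^{(r)}}=f_v\circ\delta_r+\mathrm{const}$. The
segment from $0$ to $x$ has $G$--length at most $2N(x)^{1/2}$. So if $v$ is admissible on
$B_1$ and $r\le1$, then $v^{(r)}$ is admissible on $B_{1/r}$ and
\begin{equation}\label{oscf}
|df_{v^{(r)}}|_G\le\Lambda r^\omega N^{\omega-1/2},\qquad
\osc_{B_R}f_{v^{(r)}}\le C(rR)^\omega .
\end{equation}

Normalize $v$ and $\nabla v$ to vanish at a fixed interior point. Integrating \eqref{adm}
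along segments gives $|\nabla v|\le C_R(1+|\log\min_k\ell_k|)$ on $B_R$. Hence normalized
admissible functions are equicontinuous up to the boundary. They are also bounded in
$C^{2,1/2}_{loc}$, by the Evans--Krylov and Schauder estimates~\cite{CC}. We obtain the
following.

\begin{lemma}\label{lemCompact}
Let $v_j$ be admissible on $B_1$ and let $r_j\to0$. Modulo affine functions, a subsequence
of $v_j^{(r_j)}$ converges to an entire solution, in $C^2_{loc}(\mC)$ and uniformly on each
$B_R$. The same holds for any sequence of rescalings of an entire solution.
\end{lemma}

\subsection{The maximum principle}
We call an operator $\mA=A:D^2+\del_\gamma$ \emph{controlled} if $A$ is continuous,
$0\le A\le CG^{-1}$, and $A(d\ell_k,d\ell_k)\le\ell_k$ for all $k$. The conditions
\eqref{adm} are convex. So if $v$ and $v'$ satisfy them, the operator $\mA_{v,v'}$ with
$$A=\int_0^1\big((1-\tau)D^2v'+\tau D^2v\big)^{-1}d\tau$$
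is controlled, and $\mA_{v,v'}(v-v')=f_v-f_{v'}$. We write $\mA_v=\mA_{v,v}$.

If $\mA$ is controlled and $B\Subset\mC$ is a fixed ball, then
\begin{equation}\label{bump}
\sup\nolimits_B|\mA w|\le C\sup\nolimits_B|w|+\osc_B\mA w .
\end{equation}
To see this, add to $\pm w$ a fixed bump function scaled to height $3\sup_B|w|$, and evaluate
$\mA$ at an interior maximum.

The next lemma is our form of the non-concentration estimate of~\cite{CS}.

\begin{lemma}\label{lemNC}
For small $s>0$ let $K_s$ be the compact set $\{N\le\frac32,\ \min_k\ell_k\ge3s\}$. Let
$\mA$ be controlled. Suppose that $w\le1$ and $\mA w\ge-1$ on $B_2$, and that $w\le0$ on
$K_s$. Then $w\le Cs$ on $B_1$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function of $N$ with values in $[0,1]$, equal to $0$ for $N\le1$ and
to $1$ for $N\ge\frac32$. Then $|\mA\chi|\le C_1$. Put $\Psi=\sum_k\Phi(1+\ell_k/s)$, so that
$0\le\Psi\le d\Phi(1)$. On $\{N\le\frac32\}$ consider
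$$w-\chi-2(C_1+2)s\Psi+\eps\sum_k\log(\ell_k/2).$$
This function tends to $-\infty$ at $\del\mC$. It is non-positive on $K_s$ and where
$N=\frac32$. At all other points, Lemma~\ref{lemBarrier} with $\kappa=0$ shows that its
image under $\mA$ is at least $1$. Hence it is non-positive everywhere. Let $\eps\to0$.
\end{proof}

\subsection{A Liouville theorem}
For Calabi--Yau cones with smooth link, a related result is due to Klemmensen~\cite{Kl}.

\begin{theorem}\label{theoLiouville}
Every entire solution has the form $\frac12Q(z)+v_0(y)+(\text{affine function})$, where $Q$
is a positive definite quadratic form.
\end{theorem}

\begin{proof}
Let $v$ be an entire solution and $H=(D^2v)^{-1}$.

\emph{Step 1: splitting off $E$.} Let $w$ be one of the functions $v_{ee}$, $e\in E$, or
$H(\zeta,\zeta)$, $\zeta\in E^*$. By \eqref{adm} it is bounded. The computation leading to
\eqref{bochner} gives $\mA_vv_{ee}=|D^2v_e|^2$ and $\mA_vH(\zeta,\zeta)\ge0$. Put $S=\sup w$.

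Choose $r_j\to\infty$ so that $v^{(r_j)}$ converges to an entire solution $v_\infty$. The
function corresponding to $w$ for $v^{(r_j)}$ is $w_j=w\circ\delta_{r_j}$, and
$\sup_{B_1}w_j\to S$. Fix $s$ with $Cs\le\frac12$ in Lemma~\ref{lemNC}, and put
$S_j=\sup_{K_s}w_j$. If $S_j<S$, that lemma applied to $(w_j-S_j)/(S-S_j)$ gives
$\sup_{B_1}w_j\le\frac12(S+S_j)$. Hence $S_j\to S$. The limit of $w_j$ thus attains its
supremum $S$ on $K_s$, and by the strong maximum principle it is identically $S$.

In particular $(v_\infty)_{ee}$ is constant for each $e\in E$, so $D^2(v_\infty)_e=0$. The
mixed block of $D^2v_\infty$ is therefore constant. Evaluating \eqref{adm} at $y=R\gamma$
with $R\to\infty$ shows that it vanishes. Let $Q$ be the constant form $D^2v_\infty|_E$. We
have shown that
$$D^2v|_E\le Q,\qquad H|_{E^*}\le Q^{-1}.$$
But $H|_{E^*}\ge(D^2v|_E)^{-1}$, with equality only where the mixed block of $D^2v$ vanishes.
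So this block vanishes everywhere and $D^2v|_E=Q$. We are reduced to the case $E=0$.

\emph{Step 2: a monotone quantity.} Normalize $v(0)=0$ and put
$$\psi=y\cdot\nabla v-v=\int_0^1s\,D^2v(sy)(y,y)\,ds .$$
By \eqref{adm}, $\Lambda^{-1}N\le\psi\le\Lambda N$. The map $t=\nabla v:\mC_0\to V^*$ is
proper. Indeed, $\del_\gamma v=f_v-\log\det D^2v$ tends to $-\infty$ at $\del\mC_0$, and
$D^2v\ge c|dy|^2/|y|$ forces $|\nabla v|\to\infty$ as $|y|\to\infty$. So it is a
diffeomorphism. As a function of $t$, $\psi$ is the Legendre transform of $v$, and
$dy=\mathrm{const}\cdot e^{\gamma\cdot t}dt$.

For $\lambda>0$ let $\mu_\lambda$ be the probability measure proportional to
$e^{-\lambda\psi}dy$. It has the form $e^{-U}dt$ with $\nabla_tU=\lambda y-\gamma$ and
$D^2_tU=\lambda H$. Since $\nabla_t=H\nabla_y$, Lemma~\ref{lemBL} reads
\begin{equation}\label{BL}
\Var_{\mu_\lambda}w\le\frac1\lambda\int H(dw,dw)\,d\mu_\lambda,
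\quad\text{with equality only if $w$ is affine in $y$.}
\end{equation}
Now $d\psi=D^2v\,y$, so $H(d\psi,d\psi)=y\cdot\nabla\psi$. Integration by parts along rays
gives $\int y\cdot\nabla\psi\,d\mu_\lambda=m/\lambda$. Therefore the function
$$\Theta(\lambda)=\log\Big(\lambda^m\int_{\mC_0}e^{-\lambda\psi}dy\Big)
\quad\text{satisfies}\quad
\Theta''=\Var_{\mu_\lambda}\psi-\frac m{\lambda^2}\le0 .$$
(Concavity properties of this kind are familiar for log-concave measures, see~\cite{FMW}.)
As $\Theta$ is also bounded, it is non-decreasing and has limits at $0$ and $\infty$.

\emph{Step 3: rigidity.} Suppose that $\Theta$ is constant. Then equality holds in \eqref{BL}
for $w=\psi$, so $\psi=\xi'\cdot y$ is linear. The identity $\int\nabla_tU\,d\mu_1=0$ says
that $\xi'$ is a critical point of \eqref{vol}. Hence $\xi'=\xi$, and $\Theta$ equals the
number $\Theta_0=\log\int_{\mC_0}e^{-\xi\cdot y}dy$.

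In general, the function attached to $v^{(r)}$ is $\Theta(\lambda/r)$. By
Lemma~\ref{lemCompact} and dominated convergence, the limits of $v^{(r)}$ as $r\to0$ and as
$r\to\infty$ have constant functions, equal to $\Theta(\infty)$ and $\Theta(0^+)$
respectively. Both therefore equal $\Theta_0$. So $\Theta$ is constant, and $\psi=\xi\cdot y$.
This means that $\del\psi/\del t\cdot\xi=\psi$, so the Legendre transform of $v$ solves
\eqref{berman}. By uniqueness, $v-v_0$ is linear.
\end{proof}

\subsection{The linearized equation}\label{subLinear}
We assume from now on that admissible functions exist; for the cones attached to $P$ this is
checked in \S\ref{subEnd}. Then $v_0$ satisfies \eqref{adm} on $\mC_0$, by
Lemma~\ref{lemCompact} and Theorem~\ref{theoLiouville}. Put $H_0=(D^2v_0)^{-1}$.
Differentiating $f_{v_0}=\mathrm{const}$ gives $\operatorname{div}H_0=\gamma$, and
$H_0\xi=y$ by \eqref{homog}.

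Let $d\mu_0=e^{-\xi\cdot y}dy$. Consider on $L^2(\mu_0)$ the closure of the form
$$\mE_0(w)=\int H_0(dw,dw)\,d\mu_0,\qquad w\in C_c^\infty(\mC_0).$$
Its operator is $-\mathcal O$, where $\mathcal O=H_0:D^2+(\gamma-y)\cdot\nabla$.

This operator has discrete spectrum. Indeed, $\mathcal O(\xi\cdot y)=m-\xi\cdot y$ and
$H_0(\xi,\xi)=\xi\cdot y$, so integration by parts gives
$$\int(\xi\cdot y)\,w^2d\mu_0\le C\big(\|w\|^2+\mE_0(w)\big).$$
Next write $y=y'+s\gamma$, with $y'\in\del\mC_0$ and $s=\min_k\ell_k(y)$. By \eqref{adm},
$s(\del_\gamma w)^2\le CH_0(dw,dw)$. The one-variable inequality
$w(s)^2\le C\log(2/s)\int_0^1(w^2+\tau w'^2)\,d\tau$ then gives
$$\int_{\{s<\eps\}}w^2d\mu_0\le C\eps\log(1/\eps)\big(\|w\|^2+\mE_0(w)\big).$$
Together with Rellich's theorem in the interior, these bounds show that the form domain embeds
compactly in $L^2(\mu_0)$.

By \eqref{BL} with $\lambda=1$, all eigenfunctions with eigenvalue at most $1$ are affine.
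Their eigenvalue is $0$ if they are constant, and $1$ otherwise. We denote by $1+\alpha_0$
the least eigenvalue greater than $1$. For the cone attached to a face $F$ we put
$\alpha_F=\alpha_0$.

Let $\Pi$ be the space of sums of a polynomial of degree at most $2$ in $z$ and a linear
function of $y$. By \eqref{homog}, the affine space $v_0+\Pi$ is preserved by rescaling. We
write $\dist_R(w,\Pi)$ for the distance from $w$ to $\Pi$ in $L^\infty(B_R)$. Fix
$$0<\alpha<\min(\alpha_0,\omega).$$
The next statement is a toric counterpart of~\cite[Theorem 2.14]{HS}.

\begin{proposition}\label{propHarm}
Let $M$ be an entire solution. If $w\in C^\infty(\mC)$, $\mA_Mw$ is constant and
$|w|\le C(1+N)^{1+\alpha}$, then $w\in\Pi$.
\end{proposition}

\begin{proof}
After subtracting a multiple of $\xi\cdot y$ and changing the coordinates $z$ linearly, we
have $\mA_Mw=0$ and $\mA_M=\Delta_z+H_0:D^2_y+\del_\gamma$. This operator is
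$\operatorname{div}(H\nabla\,\cdot\,)$ with $H=(D^2M)^{-1}$.

Let $\chi$ be a cut-off function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
The functions $\chi_j=\prod_k\chi(-j^{-1}\log\ell_k)$ vanish near $\del\mC$, tend to $1$, and
satisfy $\int_{B_R}H(d\chi_j,d\chi_j)\,dx\le C_R/j$. Apply Caccioppoli's inequality with the
cut-off $\chi_j\,\chi(N/R)$ and let $j\to\infty$. This shows that $\int_{B_R}H(dw,dw)\,dx$ is
finite and grows at most polynomially in $R$.

Put $d\mu=e^{-|z|^2/4}dz\,d\mu_0$ and $\mE(w)=\int H(dw,dw)\,d\mu$. Let $\mD$ be the closure
of $C_c^\infty(\mC)$ for this form. The same cut-offs show that $w\in\mD$. The operator of
$\mE$ is $X-\mA_M$, where
$$X=\tfrac12z\cdot\nabla_z+y\cdot\nabla_y .$$
Since $|Xw|^2\le CN\,H(dw,dw)$, we have $Xw\in L^2(\mu)$. Hence
$\mE(w,g)=\langle Xw,g\rangle$ for all $g\in\mD$.

All this applies to $w\circ\delta_r$, and $r\del_r(w\circ\delta_r)=X(w\circ\delta_r)$. So if
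$g$ is an eigenfunction with eigenvalue $\kappa$, then
$$\langle w\circ\delta_r,g\rangle=r^\kappa\langle w,g\rangle .$$
The left-hand side is $O(r^{1+\alpha})$ as $r\to\infty$. Thus $\langle w,g\rangle=0$ whenever
$\kappa>1+\alpha$.

The space $L^2(\mu)$ has an orthonormal basis of eigenfunctions, each the product of a
Hermite polynomial in $z$ and an eigenfunction of $\mE_0$. A Hermite polynomial of degree $j$
contributes $j/2$ to the eigenvalue. By the choice of $\alpha$, the basis elements with
$\kappa\le1+\alpha$ lie in $\Pi$.
\end{proof}

\begin{corollary}\label{coroLin}
Let $\mA_j$ be controlled operators on $B_{R_j}$, with a common constant and $R_j\to\infty$.
Suppose that their coefficients converge locally uniformly in $\mC$ to those of $\mA_M$, for
an entire solution $M$. Let $w_j$ be smooth functions such that
$$|w_j|\le CR^{1+\alpha}\ \text{ on }B_R\quad(1\le R\le R_j),\qquad
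\osc_{B_R}\mA_jw_j\to0\ \text{ for each }R .$$
Then $\dist_1(w_j,\Pi)\to0$.
\end{corollary}

\begin{proof}
By \eqref{bump}, the functions $\mA_jw_j$ are bounded on each $B_R$. By the interior
$W^{2,p}$ estimates, every subsequence of $(w_j)$ has a further subsequence converging
locally uniformly in $\mC$ to a function $w$ with $\mA_Mw$ constant.
Proposition~\ref{propHarm} gives $w\in\Pi$. Then $w_j-w$ and $\mA_j(w_j-w)$ are uniformly
bounded on $B_2$. For each small $s$, Lemma~\ref{lemNC} yields
$$\sup\nolimits_{B_1}|w_j-w|\le\sup\nolimits_{K_s}|w_j-w|+Cs .$$
Let $j\to\infty$ and then $s\to0$.
\end{proof}

\section{Proof of Theorem~\ref{theo2}}

\subsection{Estimates on the cone}
We begin with an elementary lemma of Campanato type, compare~\cite{Se}. Fix any norm on
$\Pi$.

\begin{lemma}\label{lemCamp}
Let $0<\beta<1$, and let $\mathcal W$ be a family of functions bounded by $1$ on $B_1$. One
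of the following holds.
\begin{itemize}
\item[(i)] There is $C$ such that each $w\in\mathcal W$ satisfies $|w-\pi|\le CN^{1+\beta}$
on $B_1$, for some $\pi\in\Pi$ with $|\pi|\le C$.
\item[(ii)] There are $w_j\in\mathcal W$, $r_j\to0$, $T_j\to\infty$ and $\pi_j\in\Pi$ with
$|\pi_j|\le CT_j$, such that $\hat w_j=(w_j-\pi_j)^{(r_j)}/(T_jr_j^\beta)$ satisfies
$$\dist_1(\hat w_j,\Pi)=1,\qquad|\hat w_j|\le CR^{1+\beta}\ \text{ on }B_R\quad(1\le R\le1/r_j).$$
\end{itemize}
\end{lemma}

\begin{proof}
Split $\pi\in\Pi$ into parts $\pi^{[i]}$ of degree $i\in\{0,\frac12,1\}$ with respect to
$\delta_r$. Then $\sup_{B_r}|\pi|$ is comparable to $\sum_ir^i|\pi^{[i]}|$. Suppose that
$\dist_r(w,\Pi)\le Tr^{1+\beta}$ for $r_0\le r\le1$, and let $\pi(r)$ be a best approximation
of $w$ on $B_r$. Summing over dyadic scales gives
$|\pi(r)^{[i]}-\pi(r_0)^{[i]}|\le CTr^{1+\beta-i}$. Hence
$$|\pi(r_0)|\le C(1+T),\qquad|w-\pi(r_0)|\le CTr^{1+\beta}\ \text{ on }B_r\quad(r_0\le r\le1).$$
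If $r^{-1-\beta}\dist_r(w,\Pi)$ is bounded over all $w$ and $r$, we let $r_0\to0$ and get
(i). Otherwise, choose $w_j$ and $r_j$ such that $T_j=r_j^{-1-\beta}\dist_{r_j}(w_j,\Pi)$
tends to infinity and is at least half the supremum of this ratio over $[r_j,1]$. Then
$r_j\to0$, and (ii) holds with $\pi_j=\pi(r_j)$.
\end{proof}

\begin{proposition}\label{propLocal}
There are $c,C>0$ such that, for all admissible $v,v'$ on $B_1$:
\begin{itemize}
\item[(a)] there is an entire solution $M$ with $|v-M|\le CN^{1+\alpha}$ on $B_1$;
\item[(b)] $|D^2v-D^2M|_G\le CN^\alpha$ on $B_c$;
\item[(c)] $|D^2v-D^2v'|_G\le C\eta$ on $B_c$, where
$\eta=\sup_{B_1}|v-v'|+\sup_{B_1}|d(f_v-f_{v'})|_G$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Proof of (a).} For normalized $v$, the functions $v-v_0$ are uniformly bounded on
$B_1$. Apply Lemma~\ref{lemCamp} to them with $\beta=\alpha$, and suppose that (ii) holds.
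Then
$$\hat w_j=(\tilde v_j-M_j)/e_j,\qquad\tilde v_j=v_j^{(r_j)},\qquad M_j\in v_0+\Pi,\qquad
e_j=T_jr_j^\alpha,$$
and $e_j=\dist_1(\tilde v_j-v_0,\Pi)$. Pass to a subsequence. By Lemma~\ref{lemCompact} and
Theorem~\ref{theoLiouville}, $\tilde v_j$ converges modulo affine functions, uniformly on
$B_1$, to an entire solution $M_\infty\in v_0+\Pi$. So $e_j\to0$, and the quadratic part of
$M_j$ converges to that of $M_\infty$.

For large $j$, $M_j$ is therefore an entire solution with constant $2\Lambda$. The operators
$\mA_j=\mA_{\tilde v_j,M_j}$ are controlled and converge to $\mA_{M_\infty}$. By
\eqref{oscf},
$$\osc_{B_R}\mA_j\hat w_j\le\frac{C(r_jR)^\omega}{T_jr_j^\alpha}\to0 .$$
Corollary~\ref{coroLin} now contradicts $\dist_1(\hat w_j,\Pi)=1$. Thus (i) holds, and
$|v-M|\le CN^{1+\alpha}$ for some $M\in v_0+\Pi$. Modulo affine functions $M$ is the limit of
$v^{(r)}$ as $r\to0$, so it is an entire solution.

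\emph{An estimate away from $E$.} We prove (b) and (c) by induction on $m$. We first claim
that, at any point $x=(0,y)$ with $s=N(x)\le\frac12$,
\begin{equation}\label{annulus}
|D^2v-D^2v'|_G\le C\Big(s^{-1}\sup_{B_{2s}}|v-v'|
+s^{1/2}\sup_{B_{2s}}|d(f_v-f_{v'})|_G\Big).
\end{equation}
By rescaling, we may take $s=1$ and $v,v'$ admissible on $B_2$. By compactness, it is enough
to prove the bound near each point $x_0=(0,y_0)$ of $\overline\mC$ with $N(x_0)=1$.

If $x_0\in\mC$, the bound follows from \eqref{bump} and the interior Schauder estimate for
$\mA_{v,v'}$. Otherwise put $I'=\{k:\ell_k(y_0)=0\}$. Since $y_0\neq0$, the forms $\ell_k$,
$k\in I'$, span a space of dimension $m'<m$. Let $E'$ be their common kernel in $E\times V$,
and choose a complement $V'$ containing $\gamma$. Near $x_0$, the metric $G$ is comparable to
the metric attached to $(E',V',I')$. After a fixed rescaling at $x_0$, the functions $v$ and
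$v'$ are admissible for these data, with a larger $\Lambda$. The bound then follows from (c)
for $m'$. (When $m=1$ this second case does not occur.)

\emph{Proof of (b).} At the points $(0,y)$, apply \eqref{annulus} to $v$ and $M$ and use (a).
The right-hand side is at most $C(s^\alpha+s^\omega)$, as required.

For a point $(z,y)$ with $z\ne0$, apply the same argument with base point $(z,0)$. It
produces a model $M^z$ with $|D^2v-D^2M^z|_G\le C|y|^\alpha$ at $(z,y)$. On the translate of
$B_{|z|^2}$ by $z$, statement (a) at the two base points gives
$|M^z-M|\le C|z|^{2+2\alpha}$. Since $M^z-M\in\Pi$, it follows that
$|D^2M^z-D^2M|_G\le C|z|^{2\alpha}$. This proves (b).

\emph{Proof of (c).} After a fixed rescaling we may assume that (b) holds on $B_1$ for both
$v$ and $v'$. Let $Q$ and $Q'$ be the quadratic forms of their models. The coefficient $A$ of
$\mA_{v,v'}$ then satisfies
\begin{equation}\label{coeff}
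|A-\bar Q^{-1}\oplus H_0|_G\le CN^\alpha,\qquad
\bar Q^{-1}=\int_0^1\big((1-\tau)Q'+\tau Q\big)^{-1}d\tau .
\end{equation}
In particular $\osc_{B_r}\mA_{v,v'}\pi\le C|\pi|r^\alpha$ for $\pi\in\Pi$.

Apply Lemma~\ref{lemCamp} with $\beta=\alpha/2$ to the functions $w=(v-v')/\eta$, and suppose
that (ii) holds. Let $\mA_j$ be the operator attached to the rescaled pair
$v_j^{(r_j)},v_j'^{(r_j)}$. By \eqref{coeff}, a subsequence of these operators converges to
$\mA_{\bar M}$ for an entire solution $\bar M$. Moreover
$$\osc_{B_R}\mA_j\hat w_j\le C\,\frac{(r_jR)^{1/2}+T_j(r_jR)^\alpha}{T_jr_j^{\alpha/2}}\to0 .$$
This again contradicts Corollary~\ref{coroLin}. So (i) holds, and $v-v'$ differs from an
affine function by at most $C\eta N$. Subtract this affine function from $v$ and apply
\eqref{annulus}. We obtain (c) at the points $(0,y)$ near the origin. Translation along $E$
gives it on $B_c$.
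\end{proof}

\subsection{Return to the polytope}\label{subEnd}
Let $p$ lie in the relative interior of $F$, and put $R_p=\min_{k\notin I_F}L_k(p)>0$. Give
$E=E_F$ the Euclidean norm
$$|z|_p^2=\sum_{k\notin I_F}\frac{(\nu_k\cdot z)^2}{L_k(p)} .$$
Choose a linear section $\iota_p:V\to\bR^n$ with $\iota_p(\gamma)=-p$, and use the
coordinates $x=p+z+\iota_p(y)$. We can take $\iota_p$ bounded uniformly in $p$, for instance
$\iota_p(y)=\iota(y)-\ell_{k_0}(y)(p+\iota(\gamma))$ with a fixed section $\iota$ and a fixed
$k_0\in I_F$. The constants below are then independent of $p$.

For $k\in I_F$ we have $L_k(x)=\ell_k(y)$. For $k\notin I_F$ and $N\le cR_p$ we have
$$|L_k(x)-L_k(p)|\le\sqrt{L_k(p)N}+CN\le\tfrac12L_k(p).$$
So $B_{cR_p}\subset P$. On this set $\sum_{I_F}d\ell_k^2/\ell_k\ge c|dy|^2/R_p$, which shows
that $D^2u_G$ and $G$ are comparable. By Theorem~\ref{theo1}, $u$ satisfies \eqref{adm}
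there.

Since $\del_\gamma=-p\cdot\nabla$, equation \eqref{KE} gives
$$f_u=(x-p)\cdot\nabla u-u+W+\mathrm{const},\qquad df_u=D^2u\,(x-p)+dW .$$
The first term of $df_u$ has $G$--norm at most $CN^{1/2}$. The second has $G$--norm at most
$C$, and at most $CN^{1/2}$ if $E=0$. Hence $u^{(cR_p)}$ is admissible on $B_1$, with
$\Lambda$ independent of $p$. Proposition~\ref{propLocal} gives a model $M_p$ such that, for
$N\le cR_p$ with a smaller $c$,
\begin{equation}\label{uniform}
|u-M_p|\le CN\,(N/R_p)^\alpha,\qquad|D^2u-D^2M_p|_G\le C\,(N/R_p)^\alpha .
\end{equation}
For fixed $p$, $N$ is comparable to $\varrho$ and $D^2M_p$ is comparable to $G$. This proves
Theorem~\ref{theo2}.

\section{Applications}

\subsection{The boundary condition}
We prove Theorem~\ref{theo3}. Fix one exponent $\alpha$ which is allowed for all faces. Let
$x\in P$ and put $x_s=(1-s)x$. Since $L_k(x_s)\ge s$, Theorem~\ref{theo1} gives
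$|D^2u(x_s)|\le C/s$ in the Euclidean norm. We estimate
\begin{equation}\label{path}
\nabla u(0)-\nabla u(x)=-\int_0^1s\,D^2u(x_s)\,x\;\frac{ds}s ,
\end{equation}
with all constants independent of $x$.

Let $T$ be a large constant. Call $s\in(0,1/T)$ \emph{regular} if no $L_k(x)$ lies in
$[s/T,Ts]$. The other values of $s$ form a set of bounded measure for $ds/s$, so they
contribute $O(1)$ to \eqref{path}. The regular values form at most $d+1$ intervals. On each
of them the set $I=\{k:L_k(x)<s\}$ is constant. Put
$$a_-=\max_{k\in I}L_k(x),\qquad a_+=\min_{k\notin I}L_k(x),$$
with $a_-=0$ if $I=\emptyset$. Then $Ta_-<s<a_+/T$.

Suppose that $I\ne\emptyset$. For $T$ large, the facets indexed by $I$ meet in a face
$F(s)$. By Hoffman's error bound~\cite{Ho}, there is $p\in F(s)$ with $|x-p|\le Ca_-$. Then
$L_k(p)\ge a_+/2$ for $k\notin I$. So $I=I_{F(s)}$, the point $p$ lies in the relative
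interior of $F(s)$, and $R_p\ge a_+/2$. In the coordinates of \S\ref{subEnd}, the point
$x_s=p-sp+(1-s)(x-p)$ has
$$y=s\gamma+O(a_-),\qquad|z|_p^2\le Ca_-^2/a_+,\qquad N\le Cs .$$
Thus \eqref{uniform} applies at $x_s$ if $T$ is large. By \eqref{homog},
$s\,D^2v_F(y)\gamma=\xi+O(a_-/s)$. Since $-x=\iota_p(\gamma)+O(a_-)$, and $G$ has Euclidean
size $O(1/s)$ at $x_s$, we obtain
$$-s\,D^2u(x_s)\,x=d\xi_{F(s)}+O\big(a_-/s+(s/a_+)^\alpha\big).$$
If $I=\emptyset$, the same formula holds with $\xi_{F(s)}=0$, by Theorem~\ref{theo1}. The
error has bounded integral against $ds/s$ on each interval. Therefore
\begin{equation}\label{grad}
-\nabla u(x)=\int_{\text{regular }s}d\xi_{F(s)}\,\frac{ds}s+O(1).
\end{equation}

We now turn to $u_P$. By induction $\lambda_{F'}$ vanishes on $F'$, so it is a linear
combination of the $L_k$ with $k\in I_{F'}$. Hence $|\lambda_{F'}|\le CL_{F'}$, and
$$\nabla u_P=\sum_{F'}\log L_{F'}\;d\lambda_{F'}+O(1).$$
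Up to a bounded error, $-\log L_{F'}(x)$ is the $ds/s$--measure of the set of regular $s$
with $\max_{k\in I_{F'}}L_k(x)<s$. This last condition says that $F'\supseteq F(s)$. By
\eqref{uP}, $-\nabla u_P(x)$ is therefore also equal to the right-hand side of \eqref{grad}.
So $\nabla(u-u_P)$ is bounded on the convex set $P$, and $u-u_P$ is Lipschitz.

If $P$ is simple, \eqref{vol} gives $\xi_F=\sum_{k\in I_F}L_k$ for every face. Then
$\lambda_F=L_k$ for the $k$-th facet and $\lambda_F=0$ for all other faces, so $u_P=u_G$. If
$P$ is not simple, choose a face $F$ of codimension $m<|I_F|$ and a point $p$ in its relative
interior. At $x=(1-\eps)p$, formula \eqref{grad} and $\xi\cdot\gamma=m$ give
$$-p\cdot\nabla u=m\log\eps+O(1),\qquad-p\cdot\nabla u_G=|I_F|\log\eps+O(1).$$
So $u-u_G$ is not Lipschitz. This completes the proof of Theorem~\ref{theo3}.

\subsection{Singular K\"ahler--Einstein metrics}\label{subSing}
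In action-angle coordinates $(x,\theta)$, a strictly convex function $v$ defines the K\"ahler
metric
$$g_v=\tfrac12D^2v(dx,dx)+2(D^2v)^{-1}(d\theta,d\theta).$$
For the model $M_p$, this is the product of a flat metric and the Calabi--Yau cone metric of
$F$. Two-sided bounds between positive matrices pass to their inverses, so
Theorems~\ref{theo1} and~\ref{theo2} have the following consequence.

\begin{corollary}
The metric $g_u$ is uniformly equivalent to the Guillemin metric $g_{u_G}$ on $P\times\bR^n$.
Over a neighbourhood of any $p\in\del P$, and for $\alpha$ as in Theorem~\ref{theo2},
$$|g_u-g_{M_p}|_{g_{M_p}}\le C\varrho^\alpha .$$
\end{corollary}

By~\cite{BB}, for rational $P$ the metrics $g_u$ include, on the open orbit, the toric
K\"ahler--Einstein metrics and K\"ahler--Ricci solitons of all toric log Fano varieties. The
corollary thus gives a polynomial rate at every point of such a variety. The singularities
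may be non-isolated or non-smoothable, and the cones may be irregular. The identification
with the model is symplectic, whereas those of~\cite{HS,CS} are holomorphic.

\subsection{The cross-polytope}
Let $P=\{\sum_i|x_i|<1\}$ and $W=0$. For $n=3$ the non-simple faces are the six vertices. For
$n\ge4$ there are non-simple faces of positive dimension. The faces are
$$F_\epsilon=\overline P\cap\{\epsilon\cdot x=1\},\qquad\epsilon\in\{-1,0,1\}^n\setminus\{0\}.$$
If $j=j(\epsilon)$ entries of $\epsilon$ vanish, then $F_\epsilon$ has codimension $j+1$. By
symmetry, $\xi_{F_\epsilon}=(j+1)(1-\epsilon\cdot x)$ and
$\lambda_{F_\epsilon}=c_j(1-\epsilon\cdot x)$ for some numbers $c_j$. The relations
\eqref{uP} become $\sum_i\binom ji2^ic_{j-i}=j+1$, whose solution is $c_j=(-1)^j(1-j)$. By
Theorem~\ref{theo3}, the K\"ahler--Einstein potential is
$$u=\sum_{\epsilon\ne0}(-1)^{j(\epsilon)}\big(1-j(\epsilon)\big)(1-\epsilon\cdot x)
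\log(1-\epsilon\cdot x)+(\text{Lipschitz function}).$$
The terms with $j(\epsilon)=0$ make up the Guillemin potential.

\end{document}
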